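\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theor}{Theorem}[section]
\newtheorem{Prop}[Theor]{Proposition}
\newtheorem{Lemma}[Theor]{Lemma}
\newtheorem{Cor}[Theor]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Theor]{Definition}
\newtheorem{Example}[Theor]{Example}
\newtheorem{Q}{Question}

\begin{document}

\title{Schreier graphs and the values of words in alternating groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Larsen and Shalev showed that the values of a non-trivial group word occupy at least a polynomially small proportion of the alternating group $A_n$. We determine the order of magnitude of this proportion for every word. If the word is not a proper power, then every even permutation with a cycle longer than a constant is a value. So Shalev's surjectivity conjecture for alternating groups holds outside a set of elements of bounded order, and the proportion of values tends to $1$. For the $r$-th power of such a word the proportion has order $n^{\varphi(r)/r-1}$. The proof cuts and reglues finite coverings of a wedge of circles. It also gives a new lower bound for the number of values in $\mathrm{SL}_n(q)$.
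\end{abstract}

\maketitle

\section{Introduction}

A \emph{word} is an element $w$ of the free group on generators $a_1,\dots,a_d$. Substituting elements of a group $G$ for the generators gives the \emph{word map} $G^d\to G$, whose image is denoted by $w(G)$. Every non-trivial word can be written uniquely as $w=u^r$, where $r\geq 1$ and $u$ is not a proper power. We are concerned with the set $w(A_n)$, where the word is fixed and $n$ is large.

Two problems about this set have been open for some time; see the survey \cite{Sh}. The first is to find its size. Larsen \cite{La} proved that $|w(A_n)|\geq |A_n|^{1-o(1)}$. Larsen and Shalev \cite{LS}, using algebraic geometry and analytic number theory, improved this to $|w(A_n)|\geq n^{-C}|A_n|$ for large $n$, with an absolute constant $C$ (any $C>4$ is admissible). Power words show that $C$ cannot be less than $1$.

The second is Shalev's conjecture that a word which is not a proper power is surjective on all large alternating groups. This holds for the commutator \cite{O}, and for products of two non-trivial words in disjoint sets of variables \cite{LS}. The analogous statement is true for infinite symmetric groups \cite{Ly,DM} and false for the groups $\mathrm{PSL}_2(q)$ \cite{JLO}. For a general word, Schneider and Thom \cite{ST} proved that every permutation agrees with some value at all but $o(n)$ points. To our knowledge, it was not known whether the values of a general word which is not a proper power make up a positive proportion of $A_n$. We prove the following result.

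\begin{Theor}\label{T:main}
Let $w=u^r$, where $r\geq 1$ and $u\neq 1$ is not a proper power. There is a constant $L$, depending only on $u$, with the following property. For every $n$, a permutation $\sigma\in A_n$ with a cycle of length at least $L$ belongs to $w(A_n)$ if and only if it is the $r$-th power of an element of $A_n$.
\end{Theor}

In particular, $u(A_n)$ contains every even permutation of order greater than $L!$. The constant must depend on the word, since $[a_1^{n!},a_2]$ is a law of $A_n$. Theorem \ref{T:main} leaves the surjectivity conjecture open for elements of bounded order, but it solves the first problem. We write $\varphi$ for Euler's function.

\begin{Theor}\label{T:size}
Let $w=u^r$ and $L$ be as in Theorem \ref{T:main}.
\begin{enumerate}
\item If $r=1$, then $|A_n\setminus w(A_n)|\leq n!/\lfloor n/L\rfloor!$ for all $n$.
\item There are $c_1,c_2>0$, depending only on $r$, such that for all large $n$
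$$c_1\,n^{\varphi(r)/r-1}\leq \frac{|w(A_n)|}{|A_n|}\leq c_2\,n^{\varphi(r)/r-1}.$$
\end{enumerate}
Thus $|w(A_n)|\geq n^{-1}|A_n|$ for every non-trivial word and all large $n$, and the exponent $-1$ is optimal.
\end{Theor}

The method comes from the work of Clark, Fokkink and Lukina \cite{CFL} on ends of leaves in solenoids. They replace a tower of finite coverings of a surface by a tower of Schreier graphs. Each graph is made from copies of the previous one by Schori's operation \cite{Sc} of cutting and regluing crosswise, and the leaves are analysed by following paths through the cuts. A $d$-tuple of permutations is also a Schreier graph, and the cycles of $w$ are the lifts of one closed curve to this graph. We use the same operation to join lifts together.

The difficulty is that many lifts pass through each cut, and all of them are reconnected at once. We construct a small graph in which the reconnections join three chosen lifts and have no other effect on connectivity. Completing this graph to a covering creates new, unwanted lifts. One more step in a tower of coverings multiplies the small graph and unwinds the unwanted lifts, after which there are enough copies to remove them all.

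Several other ingredients have precedents. The completion of graphs to coverings is due to M.~Hall \cite{H}, in the language of Stallings \cite{St}. Permutations with prescribed word value are built by free constructions in the infinite case \cite{Ly,DM}. Degrees of lifts in regular coverings were controlled by Stebe \cite{Ste} and Wise \cite{W}. Setting aside many small devices in order to remove a small error is the absorption method of combinatorics \cite{RRS}.

Our coverings also carry useful linear representations. For special linear groups the best general estimate known to us is that of Nikolov and Pyber \cite{NP}, in which the proportion of values decays exponentially in $n$. We obtain the following.

\begin{Theor}\label{T:SL}
For every non-trivial word $w$ there is a constant $C$ such that $|w(\mathrm{SL}_n(q))|\geq q^{-C}n^{-1}|\mathrm{SL}_n(q)|$ for all $n\geq C$ and all prime powers $q$.
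\end{Theor}

Section \ref{sec:prelim} translates the problem into the language of graphs. Section \ref{sec:main} contains the constructions and the proofs of the three theorems. Section \ref{sec:concl} describes what remains open.

\section{Preliminaries: Schreier graphs and lifts of a word}\label{sec:prelim}

Conjugate words have the same values, so we may assume that $u$ is cyclically reduced. It is convenient to work in $S_n$ rather than $A_n$. Let $F$ be the free group on $a_1,b_1,\dots,a_d,b_d$, and put
$$v=u([a_1,b_1],\dots,[a_d,b_d]),\qquad [a_i,b_i]=a_ib_ia_i^{-1}b_i^{-1}.$$
Then $v\in[F,F]$ and $v(S_n)\subset u(A_n)$. Each letter of $u$ has been replaced by a block of two positive letters followed by two negative ones. There is no cancellation between blocks, so $v$ is cyclically reduced. A cyclic shift which fixes $v$ respects the blocks, and so comes from a cyclic shift which fixes $u$. Hence $v$ is not a proper power.

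Write $v=y_1\cdots y_m$, with indices taken modulo $m$. After a cyclic shift we may assume that $y_m$ is a generator, which we call $a$. Let $k$ be the number of indices $i$ with $y_i=a^{\pm1}$, and list these indices as $\pi_1=m,\pi_2,\dots,\pi_k$. Since $v\in[F,F]$, the number $k$ is even. This notation is fixed for the rest of the paper.

\subsection{Coverings}

All graphs are directed, with edges labelled by the generators of $F$. They may be disconnected or empty. A graph is \emph{folded} if every vertex has at most one incoming and at most one outgoing edge with each label. A \emph{covering} is a finite graph in which every vertex has exactly one of each. Thus a covering with $n$ vertices is the Schreier graph of a right action of $F$ on $n$ points, or equivalently an $n$-fold covering space of a wedge of circles.

A partial injection of a finite set extends to a permutation. So every finite folded graph can be completed to a covering by adding edges.

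\subsection{Strands and circuits}

A \emph{strand} of a folded graph is a pair $(e,i)$, where $i\in\mathbb Z/m$ and $e$ is an edge whose label is $y_i^{\pm1}$. We call $i$ its \emph{position}, and we orient the strand so that it reads $y_i$. An $a$-edge $e$ carries $k$ strands, which we denote by
$$e(j)=(e,\pi_j),\qquad j=1,\dots,k.$$
The \emph{successor} of $(e,i)$ is the strand of position $i+1$ which starts where $(e,i)$ ends, if there is one. Every strand has at most one successor and at most one predecessor.

\begin{Def}
A \emph{circuit} is a periodic orbit of the successor map. It consists of $m\ell$ strands for some integer $\ell$, called its \emph{degree}.
\end{Def}

A circuit runs along a closed path without backtracking. In a covering every strand lies on a circuit. The circuits then correspond to the cycles of the permutation induced by $v$, and their degrees are the lengths of the cycles. This permutation is even, so
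\begin{equation}\label{eq:parity}
\text{number of circuits}\equiv\text{number of vertices}\pmod 2
\end{equation}
in every covering.

A \emph{type} is a finite multiset of positive integers, called its \emph{parts}. The union of types is written $\lambda+\mu$. A type is \emph{even} if it is the cycle type of an even permutation, and \emph{realised} if it is the list of degrees of the circuits of a covering. Realised types are even, and disjoint unions of coverings show that they are closed under addition. If the cycle type of $\sigma\in S_n$ is realised, then $\sigma\in v(S_n)$.

The hypothesis that $v$ is not a proper power enters only through the next lemma.

\begin{Lemma}\label{L:overlap}
Suppose that two sequences of $m$ consecutive strands run along the same path, in the same or in opposite directions. Then the directions agree and the sequences are equal.
\end{Lemma}

\begin{proof}
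Each sequence reads a cyclic shift of $v$. No non-trivial element of a free group is conjugate to its inverse, so the directions agree. The $m$ cyclic shifts of $v$ are distinct, so the positions agree.
\end{proof}

For instance, a circle labelled by $v^j$ has exactly one circuit, and its degree is $j$. We also need the following known fact \cite{Ste}, whose proof we recall.

\begin{Lemma}\label{L:regular}
For every $j\geq1$ there is $r_j\geq1$ such that the type with $r_j$ parts, all equal to $j$, is realised.
\end{Lemma}

\begin{proof}
The Magnus homomorphism sends the generators of $F$ to the units $1+X_i$ of the ring of integral power series in non-commuting variables, and it is injective \cite[Section 5.5]{MKS}. So the image of $v$ is $1+W$ plus terms of higher degree, where $W\neq0$ is homogeneous of some degree $c\geq 1$. Let $h$ be the greatest common divisor of the coefficients of $W$. Reduce modulo $hj$ and modulo all monomials of degree greater than $c$. In the resulting finite ring the image of $v^t$ is $1+tW$, so the image of $v$ has order $j$. Let $F$ act on the group of units by right multiplication.
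\end{proof}

\subsection{Switching edges}

Let $e$ and $f$ be distinct edges of a covering with the same label. To \emph{switch} them is to cut both at their midpoints and to join the initial half of each to the terminal half of the other. The result is a covering with the same vertices.

\begin{Example}
In the tower of Schreier graphs of the Schori solenoid \cite{CFL}, each graph is obtained from three copies of the preceding one by two switches, one for each of the two labels.
\end{Example}

We shall only switch $a$-edges. Regard the circuits as disjoint oriented circles. For each $j=1,\dots,k$, the switch joins the first half of $e(j)$ to the second half of $f(j)$, and the first half of $f(j)$ to the second half of $e(j)$. We can find the new circuits by making these $k$ reconnections one at a time, in any order. A reconnection between two different circles joins them into one.

An $a$-edge $p$ is a \emph{port} if its strands lie on $k$ distinct circuits $B_1,\dots,B_k$, where $p(j)\in B_j$. Let $s$ be an $a$-edge over which none of the $B_j$ passes. Switching $p$ and $s$ is called \emph{plugging $p$ into $s$}. It opens each $B_j$ at $p(j)$ and inserts it into the circuit through $s(j)$. So the circuits $B_j$ disappear, the circuits over $s$ become longer without being joined or split, and all other circuits are unchanged. On each of the two new edges, the $j$-th strand lies on the circuit which contained $s(j)$.

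\section{Coverings with prescribed circuits}\label{sec:main}

The main step is Proposition \ref{P:completion}, which completes any finite folded graph to a covering with just one new circuit. Sections \ref{ss:design}--\ref{ss:supply} prepare its proof. Theorems \ref{T:main}, \ref{T:size} and \ref{T:SL} are deduced in Sections \ref{ss:types}, \ref{ss:count} and \ref{ss:SL}.

\subsection{Graphs with prescribed incidences}\label{ss:design}

\begin{Lemma}\label{L:design}
Let $E$ be a finite set, and let $S_1,\dots,S_b$ be disjoint, non-empty, cyclically ordered sets of symbols $e(j)$, where $e\in E$ and $1\leq j\leq k$. Then there is a finite folded graph, with distinct $a$-edges indexed by $E$, which has exactly $b$ circuits $C_1,\dots,C_b$, such that the strands of $C_t$ on the edges of $E$ are precisely those of $S_t$, in the given cyclic order. The parity of the degree of each $C_t$ can be prescribed.
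\end{Lemma}

\begin{proof}
Fix an $a$-edge $e_0$ in the Cayley tree of $F$. Let $\gamma_j$ be the path formed by $e_0(j)$, the $m$ strands before it and the $m$ strands after it. Let $T$ be the union of $\gamma_1,\dots,\gamma_k$. The endpoints of these paths are at the maximal distance from $e_0$ in $T$, so they have valence one. They are also distinct. Indeed, if $\gamma_i$ and $\gamma_j$ have a common endpoint, then they share a path of length $m$ containing $e_0$, and Lemma \ref{L:overlap} gives $i=j$.

For each $e\in E$ take a copy $T_e$ of $T$, and call its central edge $e$. Whenever $f(j)$ immediately follows $e(i)$ in some $S_t$, join the end of $\gamma_i$ in $T_e$ to the start of $\gamma_j$ in $T_f$ by a new arc. Label this arc by
$$y_{\pi_i+1}\,y_{\pi_i+2}\cdots y_N,\qquad\text{where } N\geq\pi_i+m,\quad N\equiv\pi_j-1 \pmod m.$$
At most one end of an arc is attached to each endpoint, and $v$ is cyclically reduced, so the graph is folded. It has circuits $C_1,\dots,C_b$ as required.

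A closed path without backtracking cannot stay in one of the trees. So any circuit runs along the whole of some new arc, and by Lemma \ref{L:overlap} it is one of the $C_t$. Finally, replacing $N$ by $N+m$ in one arc increases the degree of the corresponding circuit by one.
\end{proof}

\subsection{Couplers}

\begin{Def}\label{D:coupler}
A \emph{coupler} consists of five distinct $a$-edges $p_1,p_2,p_3,e,f$ and $3k$ distinct circuits $B_{ij}$, where $1\leq i\leq3$ and $1\leq j\leq k$. The strands of these circuits on the five edges are required to be as follows, in cyclic order:
\begin{align*}
B_{11}&:\quad p_1(1),\ e(1),\ R_2,\ \dots,\ R_{k/2};\\
B_{21}&:\quad p_2(1),\ f(1),\ e(2);\\
B_{31}&:\quad p_3(1),\ f(2);\\
B_{ij}&:\quad p_i(j)\qquad\text{for } j\geq2.
\end{align*}
Here $R_t$ stands for the sequence $e(2t-1),\ e(2t),\ f(2t-1),\ f(2t)$.
\end{Def}

Every strand on the five edges occurs in this list, and $p_1,p_2,p_3$ are ports.

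Consider a covering $X$ with a subgraph $P$ and a collection of couplers. Suppose that no two of the couplers have a circuit in common, and that none of their circuits passes over an edge of $P$. Call a circuit \emph{ordinary} if it is not contained in $P$ and does not belong to one of the couplers. A \emph{socket} of an ordinary circuit $G$ is an $a$-edge $s$ outside $P$ such that $s(1)\in G$ and all circuits over $s$ are ordinary.

\begin{Lemma}\label{L:absorb}
Suppose that there are $c$ couplers and $g$ ordinary circuits, that $g$ is odd, that $g\leq 2c+1$, and that every ordinary circuit has a socket. Then switches of edges outside $P$ turn $X$ into a covering with exactly one circuit not contained in $P$.
\end{Lemma}

\begin{proof}
We use induction on $c$. If $c=0$, then $g=1$ and there is nothing to do. Otherwise choose a coupler, with notation as in Definition \ref{D:coupler}. The edges switched below lie outside $P$ and carry no strands of the other couplers, so $P$ and those couplers are unaffected.

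Suppose first that $g=1$. Plug $p_1$ into a socket. All strands on the two new edges lie on the ordinary circuit. Plug $p_2$ into one of these edges, and then plug $p_3$ into one of the edges thus created. There are now $c-1$ couplers and one ordinary circuit, and either of the last two new edges is a socket.

Suppose next that $g\geq3$. Choose distinct ordinary circuits $G_1,G_2,G_3$ with sockets $s_1,s_2,s_3$. Sockets of distinct circuits are distinct, since their first strands differ. Plug $p_i$ into $s_i$ for $i=1,2,3$. All the $B_{ij}$ have now been inserted into ordinary circuits, and in particular $B_{i1}$ has been inserted into $G_i$. There are still $g$ ordinary circuits. Each has a socket different from $e$ and $f$: for $G_i$ take an edge created by plugging $p_i$, and for the other circuits keep the old sockets.

Now switch $e$ and $f$. For $2\leq t\leq k/2$, the midpoints of the four strands of $R_t$ divide $G_1$ into consecutive arcs $U,V_1,V_2,V_3$, where $U$ runs from $f(2t)$ to $e(2t-1)$. The reconnections with indices $2t-1$ and $2t$ replace the circle $UV_1V_2V_3$ by the single circle $UV_3V_2V_1$. All other strands of $e$ and $f$ on $G_1$ lie in $U$, so this can be done for each $t$ in turn. The reconnection with index $1$ then joins $G_1$ to $G_2$, and the one with index $2$ joins the result to $G_3$.

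We are left with $c-1$ couplers and $g-2$ ordinary circuits, each with a socket. In both cases the induction hypothesis applies.
\end{proof}

\subsection{A covering with many couplers}\label{ss:supply}

To apply Lemma \ref{L:absorb} we need a covering in which the couplers are at least as numerous as the ordinary circuits. We obtain it as the top of a tower of two coverings.

If $P$ is a subgraph of $Y$, let $\Phi(Y,P)$ be the free group whose basis is the set of edges of $Y$ outside $P$. A circuit of $Y$ determines a conjugacy class in this group, obtained by listing its edges with their directions and omitting those in $P$.

\begin{Lemma}\label{L:collar}
Every finite folded graph $P$ is contained in a covering $Y$ such that each circuit not contained in $P$
\begin{enumerate}
\item has $m$ consecutive strands on edges outside $P$, and
\item determines a non-trivial conjugacy class in $\Phi(Y,P)$.
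\end{enumerate}
\end{Lemma}

\begin{proof}
At every vertex of $P$ add all missing incoming and outgoing edges, giving each a new vertex as its other endpoint. Perform this operation $m$ times in all, each time on the graph just obtained, and then complete to a covering $Y$. In this way trees of depth $m$ are attached to $P$, and the edges added in the completion join vertices of depth $m$.

Both statements are clear for a circuit which uses no edge of $P$. Any other circuit not contained in $P$ has the form $\alpha_1\beta_1\cdots\alpha_t\beta_t$, where the $\alpha_i$ are non-empty paths in $P$ and the $\beta_i$ are non-empty paths with all edges outside $P$. Since $\beta_i$ does not backtrack, it must reach depth $m$ before returning to $P$. So its length is at least $2m$, which proves (1).

The circuit determines the cyclic word $\beta_1\cdots\beta_t$, and each $\beta_i$ is reduced. If $m$ letters cancelled between $\beta_i$ and $\beta_{i+1}$, where indices are taken modulo $t$, then the circuit would run along a path of length $m$ in both directions. This contradicts Lemma \ref{L:overlap}. So a part of every $\beta_i$ survives cyclic reduction, which proves (2).
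\end{proof}

Note that any $m$ consecutive strands include one of the form $s(1)$.

\begin{Lemma}\label{L:supply}
There is a covering $Z$ with $c\geq1$ couplers, no two with a circuit in common, which has at most $c$ other circuits, each of them with a socket.
\end{Lemma}

\begin{proof}
By Lemma \ref{L:design} there is a finite folded graph $P_0$ which contains a coupler and has no further circuits. Embed it in a covering $Y$ as in Lemma \ref{L:collar}. Let $G_1,\dots,G_h$ be the circuits of $Y$ not contained in $P_0$, and let $\xi_1,\dots,\xi_h\in\Phi(Y,P_0)$ represent their conjugacy classes. Free groups are torsion-free and residually finite. So there is a homomorphism $\theta$ from $\Phi(Y,P_0)$ to a finite group $H$ such that each $\theta(\xi_i)$ has order at least $h$. Put $\theta(e)=1$ for the edges $e$ of $P_0$.

The vertices of $Z$ are the pairs $(x,\eta)$, where $x$ is a vertex of $Y$ and $\eta\in H$. An edge $e$ of $Y$ from $x$ to $x'$ gives, for each $\eta$, an edge of $Z$ with the same label from $(x,\eta)$ to $(x',\eta\,\theta(e))$.

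The preimage of $P_0$ consists of $c=|H|$ disjoint copies of $P_0$, each containing a coupler. Every remaining circuit of $Z$ lies over some $G_i$. The number of circuits over $G_i$ is $|H|$ divided by the order of $\theta(\xi_i)$, so there are at most $|H|$ remaining circuits in all. By Lemma \ref{L:collar}(1), each of them contains a strand $s(1)$ with $s$ outside the copies of $P_0$. Such an edge $s$ is a socket.
\end{proof}

\subsection{Completions with one new circuit}

\begin{Prop}\label{P:completion}
Let $P$ be a finite folded graph with $b$ circuits. For all sufficiently large $n\equiv b+1\pmod 2$, the graph $P$ is contained in a covering with $n$ vertices and exactly $b+1$ circuits.
\end{Prop}

\begin{proof}
Embed $P$ in a covering $Y$ as in Lemma \ref{L:collar}. Suppose that $Y$ has $n_0$ vertices, and $g_0$ circuits not contained in $P$. Let $Z$ and $c$ be as in Lemma \ref{L:supply}, and let $n_1$ be the number of vertices of $Z$. Write
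$$n=n_0+Mn_1+t,\qquad 0\leq t<n_1.$$
Let $X$ be the disjoint union of $Y$, of $M$ copies of $Z$, and of $t$ coverings with one vertex.

Then $X$ has $Mc$ couplers. Every ordinary circuit has a socket: this follows from Lemma \ref{L:collar}(1) in $Y$ and from Lemma \ref{L:supply} in the copies of $Z$, while in a covering with one vertex the $a$-loop is a socket of the only circuit. If $n$ is large, the number $g$ of ordinary circuits satisfies
$$g\leq g_0+Mc+n_1\leq 2Mc.$$
The total number of circuits is $b+3kMc+g$, and $k$ is even. So \eqref{eq:parity} gives $b+g\equiv n\pmod 2$, and $g$ is odd. Now apply Lemma \ref{L:absorb}.
\end{proof}

\begin{Cor}\label{C:port}
There is a constant $D$ such that, for all sufficiently large even $n$, some covering with $n$ vertices has a port $p$ and exactly $k$ circuits, and the circuit through $p(1)$ has degree $n-D$.
\end{Cor}

\begin{proof}
Apply Lemma \ref{L:design} to $E=\{p\}$ and the $k-1$ sets $\{p(2)\},\dots,\{p(k)\}$. Let $D$ be the sum of the degrees of the resulting circuits. Complete the graph by Proposition \ref{P:completion}, recalling that $k$ is even. The strand $p(1)$ lies on none of the old circuits, so it lies on the new one.
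\end{proof}

\subsection{Permutations with a long cycle}\label{ss:types}

\begin{Lemma}\label{L:types}
For every type $\lambda$, possibly empty, there is a number $N(\lambda)$ such that every even type of the form $\lambda+(\ell)$ or $\lambda+(\ell,\ell')$, with $\ell,\ell'\geq N(\lambda)$, is realised.
\end{Lemma}

\begin{proof}
Let $P_\lambda$ be a disjoint union of circles, with one circle labelled by $v^j$ for each part $j$ of $\lambda$. A type is even precisely when the number of its parts has the parity of their sum. So Proposition \ref{P:completion}, applied to $P_\lambda$, realises the even types $\lambda+(\ell)$ with $\ell$ large.

By Lemma \ref{L:design} there is a finite folded graph with a single circuit, in which that circuit contains all $k$ strands of an $a$-edge $s$. Fix two such graphs, one for each parity of the degree. Given an even type $\lambda+(\ell,\ell')$, choose the graph $P'$ whose circuit has degree $j\equiv\ell'\pmod2$. If $\ell$ is large, Proposition \ref{P:completion} embeds $P_\lambda\sqcup P'$ in a covering of type $\lambda+(\ell,j)$. If $\ell'$ is large, Corollary \ref{C:port} gives a covering with $\ell'-j$ vertices, all of whose circuits pass over a port $p$. Since only two graphs $P'$ are used, the bound required of each of $\ell,\ell'$ is independent of the other.

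Take the disjoint union of the two coverings and plug $p$ into $s$. All circuits of the second covering are inserted into the circuit of degree $j$, whose degree becomes $\ell'$. No other circuit changes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Put $N_0=N(\emptyset)$. By Lemmas \ref{L:regular} and \ref{L:types}, the following types, which we call \emph{blocks}, are realised:
\begin{enumerate}
\item $r_j$ parts equal to $j$, where $j<N_0$;
\item one odd part which is at least $N_0$;
\item two even parts which are both at least $N_0$.
\end{enumerate}
Let $\Lambda$ be the finite set of types in which every part $j$ is less than $N_0$ and occurs fewer than $r_j$ times. Let $N_1$ be the maximum of $N(\lambda)$ over $\lambda\in\Lambda$. Choose $L\geq N_1$ such that $L\geq N(\lambda+(j))$ for all $\lambda\in\Lambda$ and all $j<N_1$.

Let $\mu$ be an even type with a part $\ell\geq L$. Set this part aside, and remove blocks from the rest for as long as possible. What remains of $\mu$ is $\lambda+(\ell)$ or $\lambda+(\ell,\ell')$ for some $\lambda\in\Lambda$. This type is even, because blocks are even. In the first case, and in the second case if $\ell'\geq N_1$, it is realised by Lemma \ref{L:types} for $\lambda$. If $\ell'<N_1$, it is realised by Lemma \ref{L:types} for $\lambda+(\ell')$. Hence $\mu$ is realised.

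So every element of $A_n$ with a cycle of length at least $L$ lies in $v(S_n)$, and therefore in $u(A_n)$. Suppose that $\sigma$ has such a cycle and that $\sigma=\tau^r$ with $\tau\in A_n$. Then $\tau$ also has a cycle of length at least $L$. Thus $\tau\in u(A_n)$ and $\sigma\in w(A_n)$. Conversely, every element of $w(A_n)$ is an $r$-th power in $A_n$.
\end{proof}

\subsection{The number of values}\label{ss:count}

\begin{proof}[Proof of Theorem \ref{T:size}]
Let $\varepsilon_n$ be the proportion of elements of $S_n$ all of whose cycles are shorter than $L$. The length of the cycle through a given point is uniformly distributed, so
$$\varepsilon_n=\frac1n\sum_{j=1}^{L-1}\varepsilon_{n-j}\qquad\text{for } n\geq L.$$
By induction $\varepsilon_n\leq1/\lfloor n/L\rfloor!$. Together with Theorem \ref{T:main} this proves (1). It also shows that for (2) it is enough to count the $r$-th powers in $A_n$, and that we may assume $r\geq2$.

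Put $\rho=\varphi(r)/r$. Pouyanne \cite{P} proved that the proportion of $r$-th powers in $S_n$ is asymptotic to a positive constant times $n^{\rho-1}$. This gives the upper bound.

For the lower bound, note that an even permutation of order coprime to $r$ is the $r$-th power of one of its own powers. The exponential generating function of all permutations of order coprime to $r$ is
$$h(z)=\exp\Big(\sum_{\gcd(j,r)=1}\frac{z^j}{j}\Big)=\prod_{t\mid r}(1-z^t)^{-\mu(t)/t},$$
where $\mu$ now denotes the M\"obius function. The even ones have generating function $\frac12\big(h(z)+1/h(-z)\big)$. Let $s$ divide $r$, and let $\zeta$ be a primitive $s$-th root of unity. Near $\zeta$, the function $h$ is the product of a non-vanishing analytic function and $(1-z/\zeta)^{-\alpha_s}$, where
$$\alpha_s=\sum_{t:\ s\mid t,\ t\mid r}\frac{\mu(t)}t=\rho\,\frac{\mu(s)}{\varphi(s)}.$$
This equals $\rho$ for $s=1$ and $-\rho$ for $s=2$, and has absolute value at most $\rho/2$ for $s\geq3$. By singularity analysis \cite[Theorem VI.5]{FS}, the $n$-th coefficient of $h$ is asymptotic to a positive constant times $n^{\rho-1}$. If $r$ is even, then $1/h(-z)=h(z)$. If $r$ is odd, then $s=2$ does not occur, and the $n$-th coefficient of $1/h(-z)$ is $O(n^{\rho/2-1})$. The lower bound follows in both cases.

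The last assertion of the theorem holds because $\varphi(r)/r$ is positive and takes arbitrarily small values.
\end{proof}

\subsection{Special linear groups}\label{ss:SL}

A perturbation of rank one at a port turns a long cycle into an arbitrary companion matrix.

\begin{Prop}\label{P:linear}
Let $n$ and $D$ be as in Corollary \ref{C:port}, let $K$ be a field, and let $\chi\in K[T]$ be monic of degree $\ell=n-D$, with $\chi(0)\neq0$. Then $\chi$ divides the characteristic polynomial of some element of $v(\mathrm{GL}_n(K))$.
\end{Prop}

\begin{proof}
Take the covering of Corollary \ref{C:port}. Let $C_1$ be the circuit through $p(1)$, and let $p$ run from $x_0$ to $z_1$. Choose scalars $\phi(e)$ for the $a$-edges $e$, subject to $\phi(p)\neq-1$ and to $\phi(e)=0$ whenever $e(1)\notin C_1$.

Let $V$ be the vector space with the vertices as a basis. The generators other than $a$ act on $V$ by permuting the basis. For an $a$-edge $e$ from $x$ to $x'$ put
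$$x\cdot a=x'+\phi(e)z_1,\qquad\text{so that}\qquad x'\cdot a^{-1}=x-\frac{\phi(e)}{1+\phi(p)}\,x_0 .$$
Thus $y_i$ sends the start of a strand of position $i$ to its end, plus, if $i=\pi_j$, a multiple of the end of $p(j)$.

Let $U_i$ be the span of the ends of the strands of position $i$ which do not lie on $C_1$. For $j\geq2$ the end of $p(j)$ belongs to $U_{\pi_j}$. For $j=1$ the additional term vanishes on strands outside $C_1$. Hence $y_i$ maps $U_{i-1}$ into $U_i$ for every $i$, and $v$ preserves $U_m=U_0$. In the induced maps $V/U_{i-1}\to V/U_i$ the additional term survives only for $i=m$.

Let $(z_1,\dots,z_\ell)$ be the cycle of vertices corresponding to $C_1$, and put $z_{\ell+1}=z_1$. Let $e_t$ be the $a$-edge ending at $z_{t+1}$. Then $e_1,\dots,e_\ell=p$ are exactly the edges whose first strands lie on $C_1$. The vectors $z_1,\dots,z_\ell$ form a basis of $V/U_m$, on which $v$ acts by $z_t\mapsto z_{t+1}+\phi(e_t)z_1$. The characteristic polynomial of this map is
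$$T^\ell-\sum_{t=1}^{\ell}\phi(e_t)T^{\ell-t}-1,$$
and we can choose $\phi$ so that it equals $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:SL}]
Write $w=u^r$ as before, and note that $v(\mathrm{GL}_n(q))\subset u(\mathrm{SL}_n(q))$. Let $n$ be large. Put $\ell=n-D$ if $n$ is even and $\ell=n-D-1$ if $n$ is odd. Adding a trivial summand in the second case, we see that the conclusion of Proposition \ref{P:linear} holds for this $\ell$. We may assume that $\ell>n/2$.

The field $\mathbb F_{q^\ell}$ contains at least $(q^\ell-1)/r$ non-zero $r$-th powers, and at most $2q^{\ell/2}$ elements of degree less than $\ell$ over $\mathbb F_q$. So for $n$ beyond a bound independent of $q$, there are at least $q^\ell/(2r)$ elements $\beta=\alpha^r$ of degree $\ell$. For each of them, apply Proposition \ref{P:linear} to the minimal polynomial of $\alpha$ and take the $r$-th power of the resulting matrix. This gives an element of $w(\mathrm{SL}_n(q))$ with eigenvalue $\beta$.

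Since $\ell>n/2$, the minimal polynomial of $\beta$ is the only irreducible factor of degree $\ell$ of the characteristic polynomial, and it occurs once. We therefore obtain at least $q^\ell/(2r\ell)$ conjugacy classes of $\mathrm{GL}_n(q)$, all contained in $w(\mathrm{SL}_n(q))$. The corresponding centralisers embed in $\mathbb F_{q^\ell}^\times\times\mathrm{GL}_{n-\ell}(q)$, and so have order at most $q^{\ell+(D+1)^2}$. Hence
$$|w(\mathrm{SL}_n(q))|\geq\frac{|\mathrm{GL}_n(q)|}{2rn\,q^{(D+1)^2}},$$
which proves the theorem.
\end{proof}

\section{Conclusions}\label{sec:concl}

By cutting and regluing Schreier graphs we have shown that, among even permutations of large order, the only obstruction to being a value of $u^r$ is the obvious one of not being an $r$-th power in $A_n$. This determines the order of magnitude of $|w(A_n)|$ for every word. The same coverings give a proportion of values of order at least $1/n$ in $\mathrm{SL}_n(q)$ for fixed $q$. We have not removed the dependence of the constant on $q$.

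The method needs one long cycle, into which the auxiliary circuits are inserted. If $w$ is not a proper power, Theorem \ref{T:main} leaves only $O(n^L)$ conjugacy classes of $A_n$ undecided, and we have not proved Shalev's conjecture for these. The smallest case already seems to need a different idea.

\begin{Q}
Let $w$ be a non-trivial word which is not a proper power. Does $w(A_n)$ contain a $3$-cycle for all large $n$?
\end{Q}

\begin{thebibliography}{99}

\bibitem{CFL} A. Clark, R. Fokkink and O. Lukina, \emph{The Schreier continuum and ends}, Houston J. Math. 40 (2014), 569--599; arXiv:1007.0746.

\bibitem{DM} R. Dougherty and J. Mycielski, \emph{Representations of infinite permutations by words (II)}, Proc. Amer. Math. Soc. 127 (1999), 2233--2243.

\bibitem{FS} P. Flajolet and R. Sedgewick, \emph{Analytic Combinatorics}, Cambridge University Press, 2009.

\bibitem{H} M. Hall, \emph{Coset representations in free groups}, Trans. Amer. Math. Soc. 67 (1949), 421--432.

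\bibitem{JLO} S. Jambor, M. W. Liebeck and E. A. O'Brien, \emph{Some word maps that are non-surjective on infinitely many finite simple groups}, Bull. Lond. Math. Soc. 45 (2013), 907--910.

\bibitem{La} M. Larsen, \emph{Word maps have large image}, Israel J. Math. 139 (2004), 149--156.

\bibitem{LS} M. Larsen and A. Shalev, \emph{Word maps and Waring type problems}, J. Amer. Math. Soc. 22 (2009), 437--466.

\bibitem{Ly} R. C. Lyndon, \emph{Words and infinite permutations}, in: Mots, Herm\`es, Paris, 1990, 143--152.

\bibitem{MKS} W. Magnus, A. Karrass and D. Solitar, \emph{Combinatorial Group Theory}, Interscience, New York, 1966.

\bibitem{NP} N. Nikolov and L. Pyber, \emph{Product decompositions of quasirandom groups and a Jordan type theorem}, J. Eur. Math. Soc. 13 (2011), 1063--1077.

\bibitem{O} O. Ore, \emph{Some remarks on commutators}, Proc. Amer. Math. Soc. 2 (1951), 307--314.

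\bibitem{P} N. Pouyanne, \emph{On the number of permutations admitting an $m$-th root}, Electron. J. Combin. 9 (2002), R3.

\bibitem{RRS} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, \emph{A Dirac-type theorem for $3$-uniform hypergraphs}, Combin. Probab. Comput. 15 (2006), 229--251.

\bibitem{ST} J. Schneider and A. Thom, \emph{Word images in symmetric and classical groups of Lie type are dense}, Pacific J. Math. 311 (2021), 475--504.

\bibitem{Sc} R. M. Schori, \emph{Inverse limits and homogeneity}, Trans. Amer. Math. Soc. 124 (1966), 533--539.

\bibitem{Sh} A. Shalev, \emph{Some results and problems in the theory of word maps}, in: Erd\H{o}s Centennial, Bolyai Soc. Math. Stud. 25, 2013, 611--649.

\bibitem{St} J. R. Stallings, \emph{Topology of finite graphs}, Invent. Math. 71 (1983), 551--565.

\bibitem{Ste} P. F. Stebe, \emph{Conjugacy separability of certain free products with amalgamation}, Trans. Amer. Math. Soc. 156 (1971), 119--129.

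\bibitem{W} D. T. Wise, \emph{Subgroup separability of graphs of free groups with cyclic edge groups}, Q. J. Math. 51 (2000), 107--129.

\end{thebibliography}

\end{document}
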